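# Random forests in $d\ge3$ throughout the percolating phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** The arboreal gas is a random spanning forest with weight $\beta$ per edge. Bauerschmidt, Crawford and Helmuth computed its connection probabilities on tori of dimension $d\ge3$, for large $\beta$ and side lengths that are powers of a large integer. We prove their expansion for every $\beta$ at which the model percolates, and for all side lengths. This is the largest possible range of $\beta$. In dimensions three and four we also reduce the finite size error on a torus of side $n$ to $n^{-(d-2)+\varepsilon}$. The proof replaces renormalisation by two convexity properties: log-concavity of the law of an associated random Schrödinger operator, and stability of the partition function in the external field.

## 1. Introduction

By a theorem of Bauerschmidt, Crawford and Helmuth [2], the arboreal gas in $d\ge3$ percolates at low temperature, and its connection probabilities then approach their limit like the Green function of the lattice. This paper shows that the second phenomenon is a consequence of the first. We state the results in terms of forests, and then describe the random operator on which the proofs rest.

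### 1.1. Main results for the arboreal gas

Let $\Lambda$ be a finite set with symmetric edge weights $\beta_{xy}\ge0$, $\beta_{xx}=0$, and fields $h_x\ge0$. Join each $x$ to a ghost vertex $\mathfrak g$ by an edge of weight $h_x$. The arboreal gas $\mathbb P$ selects an acyclic set of edges of the extended graph with probability proportional to the product of their weights. Its partition function is
$$Z(\beta,h)=\sum_{F}\prod_{xy\in F}\beta_{xy}\prod_{T\in F}\Big(1+\sum_{x\in T}h_x\Big),\tag{1.1}$$
where $F$ runs over spanning forests of $\Lambda$ and $T$ over the trees of $F$. For $x,y\in\Lambda$, the event $x\leftrightarrow y$ refers to paths that avoid $\mathfrak g$. The magnetisation and the transversal and longitudinal correlations are
$$\begin{gathered}M_x=\mathbb P[x\leftrightarrow\mathfrak g],\qquad \tau(x,y)=\mathbb P[x\leftrightarrow y,\ x\not\leftrightarrow\mathfrak g],\\ \sigma(x,y)=(1-M_x)(1-M_y)-\mathbb P[x\not\leftrightarrow y,\ x\not\leftrightarrow\mathfrak g,\ y\not\leftrightarrow\mathfrak g].\end{gathered}\tag{1.2}$$

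Let $\Lambda_n=\mathbb Z^d/n\mathbb Z^d$, $n\ge3$, with vertices represented by $x\in\mathbb Z^d$, $|x|_\infty\le n/2$. For nearest neighbour weight $\beta$ and constant field $h$ we write $\mathbb P^{\Lambda_n}_{\beta,h}$, $M_{n,h}$, $\tau_{n,h}(x)=\tau(0,x)$ and $\sigma_{n,h}(x)=\sigma(0,x)$. The limits
$$\big(\theta,\ \tau_\beta(x),\ \sigma_\beta(x)\big)=\lim_{h\downarrow0}\lim_{n\to\infty}\big(M_{n,h},\ \tau_{n,h}(x),\ \sigma_{n,h}(x)\big)\tag{1.3}$$
exist for every $\beta$; see Lemma 2.3. The number $\theta=\theta_d(\beta)$ is the probability that the origin belongs to an infinite tree in any corresponding weak limit [2, Appendix A.3]. It vanishes for small $\beta$ and is positive for large $\beta$ [2].

Let $c_d|x|^{2-d}$ be the Green function of $-\Delta$ on $\mathbb R^d$, and put $\alpha=\min\{d-2,2\}$.

**Theorem 1.1.** *Let $d\ge3$ and $\beta>0$. If $\theta>0$, there is $D=D(d,\beta)\in(0,\beta]$ such that, for every $\kappa<1/(10d)$ and $\varepsilon>0$,*
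$$\mathbb P^{\Lambda_n}_{\beta,0}[0\leftrightarrow x]=\theta^2+\frac{2\theta c_d}{D|x|^{d-2}}+O\Big(\frac1{|x|^{d-2+\kappa}}\Big)+O\Big(\frac1{n^{\alpha-\varepsilon}}\Big),\tag{1.4}$$
*uniformly in $n\ge3$ and $x\ne0$. If $\theta=0$, the left-hand side tends to $0$ as $|x|\to\infty$, uniformly in $n$.*

In [2, Theorem 1.1] the expansion is proved for $\beta\ge\beta_0$ and $n$ a power of a large integer, with finite size error $n^{-\kappa}$ for an unspecified $\kappa>0$. For $d=3,4$, the second term of (1.4) dominates both errors whenever $1\ll|x|\le n^{1-\delta}$, for any fixed $\delta>0$. Summing over $x$ shows that the tree of the origin has expected density $\theta^2+o(1)$ for every $\beta$. Theorem 1.1 also confirms [3, Conjecture 1.6] for periodic boundary conditions, with the supercritical phase understood as $\{\beta:\theta>0\}$.

We will deduce (1.4) from the following infinite volume statement.

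**Theorem 1.2.** *If $d\ge3$ and $\theta>0$, then, with $D,\kappa,\varepsilon$ as above,*
$$\tau_\beta(x)=\frac{\theta c_d}{D|x|^{d-2}}+O\Big(\frac1{|x|^{d-2+\kappa}}\Big),\tag{1.5}$$
$$0\le\sigma_\beta(x)\le C\min\big\{|x|^{-(d-2+\kappa)},\ |x|^{-2\alpha+\varepsilon}\big\}.\tag{1.6}$$

### 1.2. The random operator and its convexity properties

For $V\in\mathbb R^\Lambda$ let $H=\operatorname{diag}(V)-(\beta_{xy})$. On the convex set where $H$ is positive definite, put
$$G=H^{-1},\qquad\psi=Gh.$$
The entries of $G$ are nonnegative. Write $G_S$ for the restriction of $G$ to $S\times S$, and let $\partial_x=\partial/\partial h_x$ and $\partial_S=\prod_{x\in S}\partial_x$. The next proposition is proved in Appendix A.

**Proposition 1.3.** *For all $\beta,h\ge0$,*
$$Z(\beta,h)=\int_{H>0}(\det H)^{1/2}\,e^{-\frac12(1,H1)-\frac12(h,Gh)+(1,h)}\prod_x\frac{dV_x}{\sqrt{2\pi}}.\tag{1.7}$$
*Suppose all $h_x>0$, and let $\mathbb E$ be the expectation for the normalised integrand. For $s\in\mathbb R$ and polynomials $F$ in the entries of $G$,*
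$$\mathbb E\det G_S=\frac{\partial_SZ}{Z},\qquad\mathbb EG_{xy}=\tau(x,y),\qquad\mathbb E\psi_x=M_x,\tag{1.8}$$
$$\partial_x\mathbb EF=-\operatorname{Cov}(F,\psi_x),\qquad\operatorname{Cov}(\psi_x,\psi_y)=\tau(x,y)-\sigma(x,y),\tag{1.9}$$
$$\mathbb E\psi_x^s=\mathbb E\psi_x^{3-s},\qquad\mathbb Ee^{V_x/4}\le3e^{h_x+\sum_y\beta_{xy}}.\tag{1.10}$$

We identify functions with multiplication operators. Let $\mathcal L\ge0$ be the Laplacian on $\Lambda$ with conductances $\beta_{xy}\psi_x\psi_y$. Since $H\psi=h$,
$$\psi H\psi=\mathcal L+h\psi,\qquad G=\psi g\psi,\qquad g:=(\mathcal L+h\psi)^{-1}.\tag{1.11}$$
For $h>0$ the map $V\mapsto t=\log\psi$ is a bijection onto $\mathbb R^\Lambda$, with $\partial V/\partial t=-\psi^{-1}H\psi$. In these coordinates (1.7) is the horospherical formula of [3]:
$$Z=\int e^{-\sum_{xy}\beta_{xy}(\cosh(t_x-t_y)-1)-\sum_xh_x(\cosh t_x-1)}\det(\mathcal L+h\psi)^{3/2}\prod_x\frac{e^{-3t_x}dt_x}{\sqrt{2\pi}}.\tag{1.12}$$

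The advantage of (1.7) is that its integrand is jointly log-concave in $(V,\beta,h)$. The second convexity property we need is due to Purbhoo. A polynomial is *stable* if it has no zero with all variables in the open upper half-plane.

**Theorem 1.4** ([13, Theorem 4.2 and Lemma 5.1], applied to the matrix $\operatorname{diag}(h)+zff^{T}$). *For $\beta\ge0$ and $f\in\mathbb R^\Lambda$, the multiaffine polynomial $(h,z)\mapsto Z(\beta,h)\,(1+z(f,\tau f))$ is stable. In particular, so is $h\mapsto Z(\beta,h)$.*

We use this through the following fact [4]: a real multiaffine stable polynomial $P$ satisfies $\partial_iP\,\partial_jP\ge P\,\partial_i\partial_jP$ at every real point.

The proof of Theorem 1.1 has three steps.

1. If $\theta>0$, block averages of $\psi$ concentrate near $\theta$. Log-concavity turns this into bounds on all moments of $\psi$ and $1/\psi$, which persist down to fields of order $n^{-d}$.
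2. The operator $\mathcal L$ is therefore nearly uniformly elliptic. The Brascamp–Lieb inequality lets us homogenise it at a polynomial rate, which gives (1.5).
3. Stability gives (1.6) for $d\le5$. For $d\ge6$ we show instead that $\tau-\sigma$ is approximately superharmonic.

### 1.3. Background and related work

Apart from [2], the closest work is that of Halberstam and Hutchcroft [10], who proved uniqueness of the infinite tree in $d=3,4$ for translation invariant Gibbs measures. Purbhoo [13] uses stability to prove negative correlation of adjacent edges. Negative correlation of general pairs of edges remains a conjecture and is not assumed here.

With $(\det H)^{-1/2}$ in place of $(\det H)^{1/2}$, the measure (1.7) is the one associated with the vertex reinforced jump process by Sabot, Tarrès and Zeng [14]. The Schur complement computation in Appendix A follows [11, 14, 15]. Log-concavity of $Z$ itself is known from [1, 5]. Spencer and Zirnbauer [17] applied the Brascamp–Lieb inequality to the bosonic hyperbolic sigma model, whose action is convex in $t$. The use of variance inequalities in homogenisation goes back to Naddaf and Spencer and to Gloria and Otto [9]. The gradient estimate in Lemma 4.1 follows an argument of Delmotte and Deuschel [8].

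### 1.4. Future directions

We do not prove that $\{\beta:\theta>0\}$ is an interval, nor that connection probabilities decay exponentially away from its closure. The exponent $\kappa$ is not optimised, and for $d\ge5$ one expects a finite size error $n^{2-d}$. Two further conclusions of [2] for large $\beta$ are not extended here: the dependence of the error terms on $\beta$, and the exact asymptotics of $\sigma_\beta$.

### 1.5. Organisation and notation

Section 2 derives inequalities valid for all $\beta$. Section 3 proves the moment bounds and compares finite and infinite volume. Sections 4 and 5 treat $\tau$ and $\sigma$, and Section 6 assembles the proofs of the theorems.

We write $N=n^d$, $\langle x\rangle=1+|x|$ and $B_\rho=\{x:|x|_\infty\le\rho\}$. The uniform probability vector on $A$ is $f_A$, and $\|f\|_g^2=(f,gf)$. Constants may depend on $d$, $\beta$ and on exponents such as $p,\varepsilon,\delta$.

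## 2. Consequences of stability and log-concavity

### 2.1. Dependence on the external field

Sending $h_x\to\infty$ on a set $S$ identifies $S$ with $\mathfrak g$. We call this *wiring* $S$ and indicate it by a superscript. The wired model has partition function $\partial_SZ$. From (1.1),
$$\partial_x\log Z=1-M_x=\tau(x,x),\qquad\sigma(x,y)=-\partial_x\partial_y\log Z=\partial_yM_x.\tag{2.1}$$

For a self-avoiding path $\gamma$, let $w(\gamma)$ be the product of its edge weights. As an index, $\gamma$ stands for its set of vertices in $\Lambda$. Let $\gamma_y$ be the path from $y$ to $\mathfrak g$ in the forest, when there is one. Contracting a path gives
$$\mathbb P[\gamma_y=\gamma]=w(\gamma)\frac{\partial_\gamma Z}{Z},\qquad\tau(x,y)=\sum_{\gamma:x\to y\text{ in }\Lambda}w(\gamma)\frac{\partial_\gamma Z}{Z}.\tag{2.2}$$
These imply the Ward identity $M=\tau h$. By (1.2) and conditioning on $\gamma_y$,
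$$\tau(x,y)-\sigma(x,y)=\mathbb P[x\leftrightarrow\mathfrak g,\,y\leftrightarrow\mathfrak g]-M_xM_y=\sum_\gamma\mathbb P[\gamma_y=\gamma]\,(M_x^\gamma-M_x).\tag{2.3}$$
The probability that $x$ and $y$ are connected in the extended graph is therefore
$$P(x,y)=M_xM_y+2\tau(x,y)-\sigma(x,y).\tag{2.4}$$

**Lemma 2.1.** *(i) $M_x$ is nondecreasing in $h$, while $\partial_SZ/Z$ and $\tau(x,y)$ are nonincreasing.*

*(ii) $0\le\sigma(x,y)\le M_x^{\{y\}}-M_x\le\tau(x,y)$.*

*(iii) Let $h\le h'$, with infinite values allowed, and let primes refer to $h'$. Then both $\tau(x,y)-\tau'(x,y)$ and $|\sqrt{\sigma(x,y)}-\sqrt{\sigma'(x,y)}|$ are at most $\sqrt{(M_x'-M_x)(M_y'-M_y)}$.*

*Proof.* By stability, $\sigma(x,y)\ge0$ at every real $h$ with $Z\ne0$. Thus $M$ is nondecreasing, and $\partial_u\log(\partial_SZ/Z)=M_u-M_u^S\le0$. With (2.2) this proves (i).

Replace $h_u$ by $h_u+z$, $z\in\mathbb R$, and put $s=z(1-M_u)/(1+z(1-M_u))$. Since $Z$ is multiaffine, every ratio $\partial_SZ/Z$ is affine in $s$. In particular, $M_x$ has slope
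$$M_x^{\{u\}}-M_x=\frac{\sigma(x,u)}{1-M_u}.$$
By (2.3) and (i), $\tau(x,y)-\sigma(x,y)\ge M_y(M_x^{\{y\}}-M_x)$. Together these give (ii).

As a function of $s$, $\sigma(x,y)$ is a quadratic polynomial that is nonnegative on $\mathbb R$, with leading coefficient $\sigma(x,u)\sigma(y,u)/(1-M_u)^2$. Its discriminant is nonpositive, which means
$$|\partial_u\sigma(x,y)|\le2\sqrt{\sigma(x,y)}\,\sqrt{\partial_uM_x\,\partial_uM_y}.$$
Integration along the segment from $h$ to $h'$ and the Cauchy–Schwarz inequality give (iii) for $\sigma$.

Theorem 1.4 also gives $\partial_u(f,\tau f)\le0$ for all real $f$. Hence $\tau-\tau'$ is positive semidefinite. Its diagonal is $M'-M$, which proves (iii) for $\tau$. $\square$

### 2.2. Convexity inequalities

Let $e\ge0$ be a direction in the space of weights $(\beta,h)$, and let $\mathcal L_e$ be the derivative of $\mathcal L+h\psi$ in this direction at fixed $\psi$.

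**Lemma 2.2.** *Let $h>0$.*

*(i) $\log Z$ is concave in $(\beta,h)$, and*
$$0\le-\partial_e^2\log Z\le\tfrac32\,\mathbb E\operatorname{tr}\big[(g\mathcal L_e)^2\big].\tag{2.5}$$

*(ii) For smooth $F(t)$ of at most exponential growth and $p=2,4,8,\dots$,*
$$\mathbb E|F-\mathbb EF|^p\le C_p\,\mathbb E\|\nabla_tF\|_g^p.\tag{2.6}$$

*(iii) For $A\subset\Lambda$, the probability that $(f_A,\psi)\le e^{-s}$ is a log-concave function of $s$.*

*Proof.* By Prékopa's theorem [12], marginals of log-concave functions are log-concave. Applied to (1.7), this gives concavity of $\log Z$. Differentiating (1.12) twice expresses $\partial_e^2\log Z$ as a variance minus the right-hand side of (2.5). This proves (i).

The negative logarithm of the density (1.7) has Hessian in $V$ equal to $\frac12(G_{xy}^2)+\psi G\psi\ge\psi G\psi$. The Brascamp–Lieb inequality [6] therefore gives
$$\operatorname{Var}F\le\mathbb E\big(\nabla_VF,(\psi G\psi)^{-1}\nabla_VF\big)=\mathbb E\|\nabla_tF\|_g^2.$$
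For (ii), apply this to $(F-\mathbb EF)^{p/2}$ and use Hölder's inequality and induction on $p$.

The random walk expansion writes $\psi_x$ as a sum of products of factors $1/V_y$ with nonnegative coefficients. Hence $\log(f_A,\psi)$ is convex in $V$, and $\{(V,s):(f_A,\psi)\le e^{-s}\}$ is convex. Prékopa's theorem gives (iii). $\square$

### 2.3. Infinite volume limit

Let $m_{\rho,h}$ be the magnetisation at $0$ when the complement of $B_\rho$ is wired. It is nonincreasing in $\rho$.

**Lemma 2.3.** *For $\rho\ge1$, $n\ge2\rho+2$ and $h>0$,*
$$0\le m_{\rho,h}-M_{n,h}\le2d\beta\min\Big\{\sum_{|u|_\infty=\rho}\tau_{n,h}(u),\ \frac1{h\rho}\Big\}.\tag{2.7}$$
*If $n,n'\ge|x|_\infty+2\rho+2$ and $h'\le h$, then*
$$|\tau_{n,h}(x)-\tau_{n',h'}(x)|\le2m_{\rho,h}-M_{n,h}-M_{n',h'},\tag{2.8}$$
*and likewise with $\sqrt\sigma$ in place of $\tau$. The limit $M(h)=\lim_nM_{n,h}$ and the limits (1.3) exist, and $\theta=\inf_{\rho,h}m_{\rho,h}=\lim_\rho m_{\rho,0}$.*

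*Proof.* Wiring the complement of $B_\rho$ leaves a model on $B_\rho$ with an additional field, at most $2d\beta$, on $\{|u|_\infty=\rho\}$. Its function $\tau$ is at most $\tau_{n,h}$. The Ward identity therefore gives the first upper bound in (2.7). Since $\sum_u\tau_{n,h}(u)\le1/h$, some shell of radius $1\le\rho'\le\rho$ contributes at most $1/(h\rho)$ to this sum. The second bound follows from $m_{\rho,h}\le m_{\rho',h}$.

For (2.8), use Lemma 2.1(iii) to compare both tori with the model that has field $h$ and is wired outside $B_\rho\cup(x+B_\rho)$. Its magnetisations at $0$ and $x$ are at most $m_{\rho,h}$. Finally, (2.7) gives $M(h)=\lim_\rho m_{\rho,h}$, and (2.8) then shows that $\tau$ and $\sqrt\sigma$ are Cauchy in both limits. $\square$

## 3. Moment bounds and the finite volume limit

Throughout Sections 3–5 we assume $\theta>0$ and work on $\Lambda_n$.

### 3.1. The susceptibility

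**Lemma 3.1.** *For every $\varepsilon>0$ there is $p$ with the following property. If $0<h\le1$ and $\mathbb E[\psi_0^p+\psi_0^{-p}]\le C_0$, then, with $C$ depending on $C_0$,*
$$\partial_hM_{n,h}\le C\Big(h^{\alpha/2-1-\varepsilon}+\frac1{h^2N}\Big).\tag{3.1}$$

*Proof.* By (2.5), $N\partial_hM_{n,h}\le\frac32\mathbb E\sum_j(h+\mu_j)^{-2}$, where $\mu_j$ are the eigenvalues of $\psi^{-1}\mathcal L$. Let $\ell=\min\{n,\lceil h^{-1/2}\rceil\}$ and partition $\Lambda_n$ into boxes $A$ with sides in $[\ell,2\ell]$. By the min–max principle, deleting the edges between boxes lowers every $\mu_j$.

Each box then has one zero eigenvalue. Its other eigenvalues are at least $\beta\lambda/X_A$, where $X_A=\max_A\psi/\min_A\psi^2$ and $\lambda$ runs over the nonzero eigenvalues of the graph Laplacian of $A$. These satisfy
$$\sum\lambda^{-2}\le C\ell^4\sum_{k\in\mathbb Z^d,\ 0<|k|_\infty\le2\ell}|k|^{-4}\le C\ell^{d+2-\alpha}\log(2\ell).\tag{3.2}$$
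Bounding maxima by $\ell^p$ norms gives $\mathbb EX_A^2\le C\ell^\varepsilon$ for large $p$. Thus $\partial_hM_{n,h}\le C(h^{-2}\ell^{-d}+\ell^{2-\alpha+2\varepsilon})$, which implies (3.1). $\square$

### 3.2. Moments of the field

**Theorem 3.2.** *For every $p\geq 1$ there are $C,K,n_0$ and $h_0>0$ such that $\mathbb E[\psi_0^p+\psi_0^{-p}]\le C$ whenever $n\ge n_0$ and $K/N\le h\le h_0$.*

*Proof.* We may take $p$ large enough for Lemma 3.1 with $\varepsilon=1/4$. Fix $0<\delta\le\theta/8$ with $64\sqrt\delta/\theta^2\le(\theta/4)^{2p+1}$. Choose $\rho$ and $0<h_1\le1$ with $m_{\rho,h_1}\le\theta+\delta$, and a box $A\ni0$ with $|B_\rho|/|A|\le\sqrt\delta/4$.

*Step 1: large magnetisation implies moment bounds.* Suppose that $n$ is large, $0<h\le h_1$, and $M_{n,h}\ge\theta-2\delta$. Wiring the complement of $B_\rho$ in Lemma 2.1(iii) gives $\tau_{n,h}(x)\le\sqrt{3\delta}$ for $x\notin B_\rho$. By (1.9) and $\sigma\ge0$, the average $\psi_A=(f_A,\psi)$ has variance at most $2\sqrt\delta$.

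Let $F(s)$ be the probability that $\psi_A\le e^{-s}$, and put $s_0=-\log2$ and $s_1=\log(2/\theta)$. The inequalities of Markov and Chebyshev give $F(s_0)\ge\frac12$ and $F(s_1)\le32\sqrt\delta/\theta^2$. By the choice of $\delta$,
$$F(s_1)/F(s_0)\le e^{-(2p+1)(s_1-s_0)}.$$
Since $F$ is log-concave, $F(s)\le e^{-(2p+1)(s-s_1)}$ for all $s\ge s_1$. Hence $\mathbb E\psi_A^{-2p}\le C$.

For neighbours $x,y$, the equation $H\psi=h$ gives $\psi_y/\psi_x\le V_x/\beta$. By (1.10), all moments of $\psi_A/\psi_0$ are thus bounded by constants depending on $A$. The Cauchy–Schwarz inequality gives $\mathbb E\psi_0^{-p}\le C$, and $\mathbb E\psi_0^{p+3}=\mathbb E\psi_0^{-p}$ by (1.10).

*Step 2: the magnetisation stays large.* Under the hypotheses of Step 1, Lemma 3.1 gives $\partial_hM_{n,h}\le C_1(h^{-3/4}+h^{-2}N^{-1})$. Choose $h_0\le h_1$ and $K$ with $C_1(4h_0^{1/4}+1/K)\le\delta/2$. For large $n$ we have $M_{n,h_0}\ge\theta-\delta/2$.

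If $K/N\le h\le h_0$ and $M_{n,h}\ge\theta-2\delta$, integration over $[h,h_0]$ shows that in fact $M_{n,h}\ge\theta-\delta$. By continuity in $h$, the latter bound holds on all of $[K/N,h_0]$. Step 1 therefore applies on this interval. $\square$

Put $b=\max_x\max\{\psi_x,1/\psi_x\}$. Given $p$ and $\varepsilon$, Theorem 3.2 provides $K,n_0,h_0$ such that (3.1) and the following bounds hold for $n\ge n_0$ and $K/N\le h\le h_0$:
$$\mathbb Eb^p\le Cn^\varepsilon,\qquad M(h)-\theta\le Ch^{\alpha/2-\varepsilon}.\tag{3.3}$$
The second follows by integrating (3.1) over $[h',h]$, and letting $n\to\infty$ and then $h'\downarrow0$.

### 3.3. Finite volume limit

Let $q_t(x,y)=e^{-t\psi^{-1}\mathcal L}(x,y)/\psi_y$ be the heat kernel with respect to the measure $\psi$, and put
$$R_\mu=(\mathcal L+\mu\psi)^{-1}=\int_0^\infty e^{-\mu t}q_t\,dt,\qquad\text{so that }g=R_h.\tag{3.4}$$
We use the standard deterministic estimates
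$$q_t(x,y)\le Cb^C\big((1+t)^{-d/2}+N^{-1}\big),\qquad q_t(x,y)\le Cb\exp\Big(-\frac{|x-y|}{1+\sqrt{bt}}\Big).\tag{3.5}$$
The first follows from the Nash inequality on $\Lambda_n$ [16, Section 2.3], because the conductances and the measure are within a factor $b^2$ of constants. The second is the Davies bound $q_t(x,y)\le b\,e^{-s|x-y|+Cbs^2t}$, $0\le s\le1$, for jump rates at most $2d\beta b$ [7].

**Proposition 3.3.** *Let $\varepsilon>0$, $\delta\in(0,1]$ and $h=n^{-2+\delta}$. For $|x|_\infty\le n/2$,*
$$|M_{n,h}-\theta|+|\tau_{n,h}(x)-\tau_\beta(x)|+|\sigma_{n,h}(x)-\sigma_\beta(x)|\le Ch^{\alpha/2-\varepsilon}.\tag{3.6}$$
*Moreover, $\sigma_\beta(x)\le C|x|^{-2\alpha+\varepsilon}$ for all $x\ne0$.*

*Proof.* Let $\rho=\lfloor n/10\rfloor$ and $n'\in\{n,n^5\}$. For $|u|_\infty=\rho$, the quantity $\tau_{n',h}(u)=\mathbb E[\psi_0R_h(0,u)\psi_u]$ decays faster than any power of $n$. To see this, split (3.4) at $t=n^{2-\delta/2}$ and apply (3.5) on the event $b\le n^{\delta/4}$. The complementary event is controlled by (3.3).

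By (2.7), it follows that $m_{\rho,h}-M_{n',h}\le Ch$. The second bound in (2.7), with a radius of order $n^5$, gives $M_{n^5,h}\le M(h)+Ch$. Hence, by (3.3),
$$\theta-Ch\le M_{n,h}\le m_{\rho,h}\le\theta+Ch^{\alpha/2-\varepsilon}.$$
Now (3.6) follows from (2.8) on letting $n'\to\infty$ and then $h'\downarrow0$.

Taking $\delta$ small, we have also shown that $m_{\rho,0}-\theta\le C\rho^{-\alpha+\varepsilon}$ for every $\varepsilon>0$. For $\rho=\lfloor|x|_\infty/2\rfloor-1$, wiring the complement of $B_\rho\cup(x+B_\rho)$ makes the two boxes independent, so that $\sigma(0,x)$ vanishes. Lemma 2.1(iii) gives $\sqrt{\sigma_\beta(x)}\le m_{\rho,0}-\theta$. $\square$

The three terms in (2.4) change by order one as $h\downarrow0$ with $n$ fixed. We show next that their sum $P_{n,h}(x)=P(0,x)$ hardly changes.

**Proposition 3.4.** *For every $\varepsilon>0$, uniformly in $x\ne0$,*
$$\mathbb P^{\Lambda_n}_{\beta,0}[0\leftrightarrow x]=\theta^2+2\tau_\beta(x)-\sigma_\beta(x)+O(n^{-\alpha+\varepsilon}).$$

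*Proof.* We may assume that $n$ is large. Let $e$ be the direction that adds unit weight to $\{y,y+x\}$ for every $y$. Then $\partial_e\log Z=N(1-P_{n,h}(x))$. By concavity of $\log Z$,
$$N|\partial_hP_{n,h}(x)|\le(-\partial_e^2\log Z)^{1/2}\,(N\partial_hM_{n,h})^{1/2}.$$
Let $\Pi$ project onto functions of mean zero, and let $\Delta$ be the lattice Laplacian. Then $0\le\mathcal L_e\le4b^2\Pi$ and $\Pi g\Pi\le b^2\beta^{-1}(-\Delta)^{-1}\Pi$. By (2.5), (3.3) and the analogue of (3.2) for the torus, $-\partial_e^2\log Z\le Cn^{d+2-\alpha+\varepsilon}$ for $K/N\le h\le h_0$. With (3.1), this gives
$$|\partial_hP_{n,h}(x)|\le Cn^{-(d-2+\alpha)/2+\varepsilon}\big(h^{-1}+n^{d/2}h^{\alpha/4-1/2-\varepsilon}\big).$$
The integral of the right-hand side over $[K/N,n^{-2+\varepsilon}]$ is $O(n^{-\alpha+C\varepsilon})$. By (2.4) and (3.6), $P_{n,h}(x)$ therefore equals $\theta^2+2\tau_\beta(x)-\sigma_\beta(x)+O(n^{-\alpha+C\varepsilon})$ on this interval.

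To reach $h=0$, consider the polynomial
$$F(s)=\frac{Z(\beta,s/N)}{Z(\beta,0)}\big(P_{n,s/N}(x)-P_{n,K/N}(x)\big).$$
By (1.1), its $j$th coefficient is at most $1/j!$ in modulus, and we have shown that $|F|\le Cn^{-\alpha+C\varepsilon}$ on $[K,2K]$. Truncating $F$ at degree $m=\lfloor\varepsilon\log n\rfloor$ changes it on this interval by less than any power of $1/n$. By Chebyshev's extremal property, a polynomial of degree $m$ is bounded at $0$ by $6^m$ times its maximum modulus on $[K,2K]$. Hence $|F(0)|\le Cn^{-\alpha+C\varepsilon}$. This suffices because $\varepsilon$ is arbitrary. $\square$

## 4. Computation of the transversal correlation

In this section and the next, $r$ is a large power of $2$, and
$$n=r^{3d}+1,\qquad h=1/n,\qquad a=\frac1{10d},\qquad M=M_{n,h}.$$
By (3.6), $M$, $\tau_{n,h}$ and $\sigma_{n,h}$ are within $O(r^{-d})$ of their limits.

For deterministic $Y>0$, write $X\prec Y$ or $X=O_\prec(Y)$ if $\|X\|_{L^p}\le C_{p,\varepsilon}r^\varepsilon Y$ for all $p$ and $\varepsilon>0$. Such bounds are preserved under products and under maxima over polynomially many indices. By (3.3), $b\prec1$. We call $X$ *negligible* if $X\prec r^{-p}$ for all $p$. Truncation gives the following rule: if $X\prec Y$ and $0\le\Phi\prec r^C$, then
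$$\mathbb E[|X|\Phi]\prec Y(\mathbb E\Phi+r^{-p})\quad\text{for every }p.\tag{4.1}$$

### 4.1. Estimates for the resolvent

Let $h\le\mu\le1$ and $\bar R_\mu(y)=\mathbb ER_\mu(0,y)$. By (3.5), $R_\mu(0,y)$ is negligible for $|y|\ge r^\varepsilon\mu^{-1/2}$. Similarly, if $|y|\ge r^\varepsilon$, the part $t\le r^{-\varepsilon}|y|^2$ of the integral (3.4) for $R_\mu(0,y)$ is negligible.

**Lemma 4.1.** *For all $y$, and respectively for neighbours $y,y'$ with $|y|\ge r^{1/3}$,*
$$R_\mu(0,y)\prec\langle y\rangle^{2-d},\qquad\bar R_\mu(y')-\bar R_\mu(y)\prec|y|^{1-d}.\tag{4.2}$$

*Proof.* For the first bound, integrate the first estimate in (3.5) over the remaining times and use $(hN)^{-1}=n^{1-d}$.

For the second, write $q_{2t}(0,y)=\sum_z\psi_zq_t(0,z)q_t(z,y)$ and let $e=y'-y$. The Cauchy–Schwarz inequality and translation invariance give
$$\big(\mathbb E|q_{2t}(0,y')-q_{2t}(0,y)|\big)^2\le\mathbb Eq_{2t}(0,0)\cdot\mathbb E\Big[\psi_0\sum_z|q_t(0,z+e)-q_t(0,z)|^2\Big].$$
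The last sum is at most $b^2\beta^{-1}(q_t(0,\cdot),\mathcal Lq_t(0,\cdot))$, which is at most $b^2(\beta t)^{-1}q_t(0,0)$ by the spectral theorem. Hence $\mathbb E|q_{2t}(0,y')-q_{2t}(0,y)|\prec t^{-1/2}(t^{-d/2}+N^{-1})$. Integrate against $e^{-2\mu t}$ over $2t\ge r^{-\varepsilon}|y|^2$. $\square$

**Lemma 4.2.** *Let $A,A'$ be boxes with sides in $[\ell,2\ell]$, and let $\phi(y)=e^{ik\cdot y}$ be a character of $\Lambda_n$. Then $(f_A,R_\mu f_{A'})$ and $(f_A,\mu R_\mu\psi\phi)$ differ from their means by $O_\prec(\ell^{-3(d-2)/2})$ and $O_\prec(\ell^{-(d-2)/2})$, respectively.*

*Proof.* Put $f=f_A$, $\omega=R_\mu f\ge0$ and $v=R_\mu f'$, where $f'=f_{A'}$ in the first case and $f'=\mu\psi\phi$ in the second. By (4.2), $\max\omega$ and $\|f\|_g^2$ are $O_\prec(\ell^{2-d})$. The number $J=\max|v|$ is $O_\prec(\ell^{2-d})$ in the first case, and at most $1$ in the second by the maximum principle.

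For fixed $\omega$ and $v$ we have $\nabla_t(\omega,\mathcal Lv)=\omega\mathcal Lv+v\mathcal L\omega-\mathcal L(\omega v)$. It follows that
$$\nabla_t(f,v)=(\mathcal L+h\psi)(\omega v)+(\mu-h)\psi\omega v-vf-\omega f'.\tag{4.3}$$
In the second case the last term is absent, being cancelled by the derivative of $f'$.

Since $g$ has nonnegative entries, $\|vf\|_g\le J\|f\|_g$, and in the first case $\|\omega f'\|_g\le\max\omega\,\|f'\|_g$. For the same reason and by the spectral theorem, $\|\mu\psi\omega v\|_g\le J\|\mu\psi\omega\|_g\le J\|f\|_g$. The squared norm of the first term in (4.3) is at most
$$\begin{aligned}(\omega v,(\mathcal L+\mu\psi)\omega v)&=\operatorname{Re}(\omega^2v,f')+\beta\sum_{yz}\psi_y\psi_z(\omega_y-\omega_z)^2\operatorname{Re}(\bar v_yv_z)\\&\le J(\omega^2,|f'|)+J^2\|f\|_g^2,\end{aligned}$$
where the sum is over edges. Here $(\omega^2,|f'|)$ is at most $\max\omega^2$ in the first case and at most $\|f\|_g^2$ in the second. The claims follow from (2.6). $\square$

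**Lemma 4.3.** *For $r^{1/2}\le|y|\le r^2$,*
$$R_\mu(0,y)-\bar R_\mu(y)\prec|y|^{2-d-1/(4d)}.\tag{4.4}$$

*Proof.* Let $L=|y|^{1-1/(4d)}$, $s=L^2$ and $\ell=\lceil|y|^{3/4}\rceil$. The probability vectors $\xi=\psi q_s(0,\cdot)$ and $\xi'=\psi q_s(y,\cdot)$ have entries $O_\prec(L^{-d})$. They have negligible mass at distance more than $r^\varepsilon L$ from $0$ and $y$, respectively. By the semigroup property,
$$R_\mu(0,y)=e^{-2\mu s}(\xi,R_\mu\xi')+\text{negligible}.$$

Partition $\Lambda_n$ into boxes with sides in $[\ell,2\ell]$, and let $\Pi$ now denote averaging over each box. The Poincaré inequality on these boxes gives $\|\xi-\Pi\xi\|_g\prec\ell\|\xi\|_2\prec\ell L^{-d/2}$. By (4.2), $\|\xi\|_g$ and $\|\Pi\xi\|_g$ are $O_\prec(L^{1-d/2})$. The same bounds hold for $\xi'$. Since $R_\mu\le g$ as quadratic forms,
$$(\xi,R_\mu\xi')=\sum_{A,A'}\xi(A)\xi'(A')\,(f_A,R_\mu f_{A'})+O_\prec(\ell L^{1-d}).$$
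By Lemmas 4.1 and 4.2, for boxes within $r^\varepsilon L$ of $0$ and $y$ respectively,
$$(f_A,R_\mu f_{A'})=\bar R_\mu(y)+O_\prec\big(\ell^{-3(d-2)/2}+r^\varepsilon L|y|^{1-d}\big).$$
As $\varepsilon$ is arbitrary, $R_\mu(0,y)$ is within $O_\prec(|y|^{2-d-1/(4d)})$ of the deterministic number $e^{-2\mu s}\bar R_\mu(y)$. This implies (4.4). $\square$

Define $T_\mu(y)=M^{-1}\mathbb E[\psi_0R_\mu(0,y)\psi_y]$. Then $\mu T_\mu$ is a probability distribution, and $\tau_{n,h}=MT_h$. By (1.9), Lemma 2.1(ii) and (4.2),
$$0\le\mathbb E\psi_0\psi_y-M^2\le\tau_{n,h}(y)\prec\langle y\rangle^{2-d}.$$
Hence (4.4) gives $T_\mu(y)=M\bar R_\mu(y)+O_\prec(|y|^{2-d-1/(4d)})$ in the range of Lemma 4.3. With (4.2), we obtain
$$T_\mu(x+z)-T_\mu(x)\prec r^{2-d-a}+|z|r^{1-d}\qquad(r\le|x|\le2r,\ |z|\le r/2).\tag{4.5}$$

### 4.2. The diffusion constant

**Proposition 4.4.** *There are $D_r>0$, with $D_r\le\beta+o(1)$, such that for $r\le|x|\le2r$,*
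$$\tau_\beta(x)=\frac{\theta c_d}{D_r|x|^{d-2}}+O_\prec(r^{2-d-a}).$$

*Proof.* Let $\nu=r^{-2+(d+1)a}$ and $\mu=r^{-2-3a}$. We consider characters $\phi(y)=e^{ik\cdot y}$ with $|k|\le r^{-1+a}$, so that $|k|^2/\nu\le r^{-(d-1)a}$. Note that $\hat T_\nu(k)=(NM)^{-1}\mathbb E(\psi\phi,R_\nu\psi\phi)$.

*Step 1: expansion at mass $\nu$.* The distribution $\nu T_\nu$ has the symmetries of the lattice, and by (3.5) its $j$th moments are $O_\prec(\nu^{-j/2})$. Hence there is $D_r\prec1$ such that
$$\nu\hat T_\nu(k)=1-D_r|k|^2/\nu+O_\prec(|k|^4/\nu^2).\tag{4.6}$$
To bound $D_r$, use the identity
$$NM(1-\nu\hat T_\nu(k))=\mathbb E\min_u\Big\{\nu^{-1}(u,\mathcal Lu)+\sum_y\psi_y|u_y-\phi_y|^2\Big\}.$$
Taking $u=\phi$ and using $\mathbb E\psi_y\psi_z\le M$, which follows from (1.9) and (2.3), bounds the right-hand side above by $NM\beta|k|^2/\nu$. Replacing $\psi$ by its minimum bounds it below by $cN\,\mathbb E[b^{-2}]\,|k|^2/\nu$. Comparison with (4.6) at $|k|$ of order $1/r$ gives $D_r\le\beta+o(1)$ and $1/D_r\prec1$.

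*Step 2: change of mass.* Let $v=\nu R_\nu\psi\phi$. Then $|v|\le1$, the field $v\bar\phi$ is stationary, and $(v,\mathcal Lv)\le\nu\sum_y\psi_y$. Hence $\mathbb E|v_y-v_z|^2\prec\nu$ for neighbours $y,z$.

For a box $A\ni0$ of side $\lceil\nu^{-1/3}\rceil$, it follows that $\mathbb E|v_0-(f_A,v)|^2\prec\nu^{1/3}$. By Lemma 4.2, also $\operatorname{Var}(f_A,v)\prec\nu^{1/3}$. The constant closest to $v_0$ in $L^2$ with weight $\psi_0$ is $\mathbb E[\psi_0v_0]/M=\nu\hat T_\nu(k)$, so (4.1) gives
$$\mathbb E\big[\psi_0|v_0-\nu\hat T_\nu(k)|^2\big]\prec\nu^{1/3}.$$
Insert this into $R_\mu-R_\nu=(\nu-\mu)R_\mu\psi R_\nu$ and use $|R_\mu\psi\phi|\le1/\mu$. The result is
$$\hat T_\mu-\hat T_\nu=(\nu-\mu)\hat T_\mu\hat T_\nu+O_\prec(\nu^{1/6}/\mu).$$
Since $(13d+19)a\le2$, we have $\nu^{7/6}/\mu\le r^{-(d-1)a}$. Dividing by $\hat T_\nu$ and using (4.6) therefore gives
$$\hat T_\mu(k)=\frac{1+O_\prec(r^{-(d-1)a})}{\mu+D_r|k|^2}.\tag{4.7}$$

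*Step 3: Fourier inversion.* Fix a smooth radial $\chi$, supported in the unit ball, with $\chi(0)=1$. Consider
$$S(x)=N^{-1}\sum_k\chi(r^{1-a}k)\,\hat T_\mu(k)\,e^{-ik\cdot x}.$$
This is the convolution of $T_\mu$ with a kernel of mass one and bounded $\ell^1$ norm that decays rapidly beyond distance $r^{1-a}$. By (4.5), $S(x)=T_\mu(x)+O_\prec(r^{2-d-a})$.

On the other hand, the error term in (4.7) contributes $O_\prec(r^{-(d-1)a}r^{(2-d)(1-a)})=O_\prec(r^{2-d-a})$ to $S(x)$. By Poisson summation, the main term contributes the periodisation of the Green function of $\mu-D_r\Delta$ on $\mathbb R^d$, mollified at scale $r^{1-a}$. Since $r\sqrt\mu\le r^{-a}$ and $n\sqrt\mu\ge r$, this equals $c_dD_r^{-1}|x|^{2-d}+O_\prec(r^{2-d-a})$.

Finally, (3.5) and $1-e^{-\mu t}\le(\mu t)^{1/3}$ give
$$0\le T_h(x)-T_\mu(x)\prec(\mu r^2)^{1/3}r^{2-d}=r^{2-d-a}.$$
The claim follows from $\tau_{n,h}=MT_h$ and (3.6). $\square$

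## 5. The longitudinal correlation in $d\ge6$

For $d\le5$ we have $2\alpha\ge d-1$, so Proposition 3.3 already gives (1.6). This section treats the remaining dimensions.

**Proposition 5.1.** *If $d\ge6$ and $r\le|x|\le2r$, then $\sigma_{n,h}(x)\prec r^{2-d-a}$.*

By (3.1), $\sum_y\sigma_{n,h}(y)=\partial_hM_{n,h}\prec1$, so the bound holds on average over $x$. We make it pointwise by proving a mean value inequality for $\tau-\sigma$. In this section we drop the subscripts $n,h$.

### 5.1. Decomposition along the path to the ghost

Let $\eta$ denote a self-avoiding path to $\mathfrak g$, with first vertex $u=u(\eta)\in\Lambda_n$, and let $\eta'$ be the path with $u$ removed. Define $\iota_x(\eta)=M_x^\eta-M_x^{\eta'}$. Applying Lemma 2.1 with $\eta'$ wired gives
$$0\le\iota_x(\eta)\le\tau^{\eta'}(u,x)\le\tau(u,x)\prec\langle u-x\rangle^{2-d}.\tag{5.1}$$
Summing $\iota_x$ over the final segments of $\gamma$ gives $M_x^\gamma-M_x$. Thus (2.3) becomes
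$$\tau(x,y)-\sigma(x,y)=\sum_\eta\iota_x(\eta)\,\mathbb P[\eta\subset\gamma_y].\tag{5.2}$$

**Lemma 5.2.** *For $\rho\ge|x|$, we have $\sum_{\eta:\,|u|\le\rho}\iota_x(\eta)\,\mathbb P[\gamma_u=\eta]\prec\rho$.*

*Proof.* For $\eta$ starting at $0$, let $X(\eta)=\sum_{|y|\le2\rho}\iota_y(\eta)$. By translation invariance it suffices to bound $\sum_\eta\mathbb P[\gamma_0=\eta]X(\eta)$. By (2.2) and (5.1),
$$\mathbb P[\eta\subset\gamma_y]=\mathbb P[\gamma_0=\eta]\,\frac{\tau^{\eta'}(0,y)}{1-M_0^{\eta'}}\ge\mathbb P[\gamma_0=\eta]\,\iota_y(\eta).$$
Consequently,
$$\sum_{\eta}\mathbb P[\gamma_0=\eta]X(\eta)^2\le\sum_{|y|,|z|\le2\rho}\ \sum_{\eta:\,u=0}\iota_z(\eta)\,\mathbb P[\eta\subset\gamma_y]\le\sum_{|z|\le4\rho}\tau(0,z)\prec\rho^2.$$
In the second inequality we translated by $-y$ and used (5.2). The Cauchy–Schwarz inequality completes the proof. $\square$

Given $\psi$, consider the weighted spanning tree of the extended graph with conductances $\beta\psi_y\psi_z$ and $h\psi_y$. By the matrix-tree theorem and (1.11), it contains a path $\gamma$ from $y$ to $\mathfrak g$ with probability $\pi(\gamma)=\psi_y^{-1}w(\gamma)\det G_\gamma$. In particular, $\mathbb P[\gamma_y=\gamma]=\mathbb E[\psi_y\pi(\gamma)]$ by (1.8) and (2.2).

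Let $Q_\eta(y)$ be the probability that the random walk in this network, started at $y$, first meets $\eta$ at $u$. By Wilson's algorithm [18], started from $u$, the path of the tree from $y$ to $\mathfrak g$ contains $\eta$ with probability $\pi(\eta)Q_\eta(y)$. We may therefore define
$$\Phi_y=\sum_{\gamma:y\to\mathfrak g}(M_x^\gamma-M_x)\,w(\gamma)\det G_\gamma=\psi_y\sum_\eta\iota_x(\eta)\pi(\eta)Q_\eta(y).$$
Then $0\le\Phi_y\le\psi_y$, and
$$\mathbb E\Phi_y=\tau(x,y)-\sigma(x,y),\qquad\mathbb E[\psi_0\Phi_y]\ge M\,\mathbb E\Phi_y.\tag{5.3}$$
The inequality holds because $\operatorname{Cov}(\det G_\gamma,\psi_0)=-\partial_0(\partial_\gamma Z/Z)\ge0$, by (1.8), (1.9) and Lemma 2.1(i).

### 5.2. The mean value inequality

*Proof of Proposition 5.1.* Let $\nu=r^{-2+2a}$ and $R=R_{h+\nu}$. The function $Q_\eta$ vanishes on $\eta'$ and satisfies $(\mathcal L+h\psi)Q_\eta\ge0$ off $\eta'$. Thus $\nu R\psi Q_\eta-Q_\eta$ is a subsolution of $\mathcal L+(h+\nu)\psi$ off $\eta'$. By the maximum principle,
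$$Q_\eta(0)\ge\nu(R\psi Q_\eta)(0)-\nu\sum_{z\in\eta'}\frac{R(0,z)}{R(z,z)}\,(R\psi Q_\eta)(z).$$
We have $Q_\eta(y)\le g(y,u)/g(u,u)$, and $1/g(z,z)\le1/R(z,z)\prec1$. By (4.2), $(R\psi Q_\eta)(z)\prec\langle z-u\rangle^{4-d}$ uniformly in $\eta$. Also, $R(0,z)$ is negligible for $|z|>r$. Multiplying by $\psi_0\iota_x(\eta)\pi(\eta)$ and summing over $\eta$ gives, for some $X\prec1$,
$$\Phi_0\ge\nu\sum_y\psi_0R(0,y)\Phi_y-X\mathcal E-\text{negligible},\tag{5.4}$$
where
$$\mathcal E=\nu\sum_\eta\iota_x(\eta)\pi(\eta)\sum_{z\in\eta,\ |z|\le r}\langle z\rangle^{2-d}\langle z-u\rangle^{4-d}.$$

*The error term.* Put $j=r^{1-2a}$ and $\rho=r^{1+a}$. First consider the terms of $\mathcal E$ with $|z|\le j$ or $|u|>\rho$. The total $\pi$-weight of paths from $u$ through $z$ is at most $g(u,z)/g(z,z)\prec\langle u-z\rangle^{2-d}$. By (5.1) and $d\ge6$, these terms contribute at most
$$O_\prec\Big(\nu\sum_{z,u}\langle z\rangle^{2-d}\langle u-z\rangle^{6-2d}\langle u-x\rangle^{2-d}\Big)\prec\nu j^2r^{2-d}+\nu r^2\rho^{8-2d}\prec r^{2-d-2a},$$
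with the sum restricted to the stated range.

The remaining terms are bounded by $\nu j^{2-d}\sum_{\eta:|u|\le\rho}\iota_x(\eta)\pi(\eta)Y(\eta)$, where $Y(\eta)=\sum_{z\in\eta}\langle z-u\rangle^{4-d}$. Under $\pi$, the path from $u$ lies in the range of a random walk. By the strong Markov property, the $p$th moment of $Y$ is therefore at most
$$p!\Big(\max_y\sum_z\frac{g(y,z)}{g(z,z)}\langle z-u\rangle^{4-d}\Big)^p\prec1.$$
Truncating $Y$ and $1/\psi_u$ as in (4.1) and using Lemma 5.2, the expectation of the remaining terms is $O_\prec(\nu j^{2-d}\rho)=O_\prec(r^{2-d-4/5})$. Thus $\mathbb E[X\mathcal E]\prec r^{2-d-a}$.

*The main term.* Keep in (5.4) only the $y$ in the annulus $\mathcal A=\{j\le|y|\le r^{1-a+\varepsilon}\}$, with $\varepsilon$ small. For these $y$ we have $\mathbb E\Phi_y\prec r^{2-d}$. Put $W(y)=\nu M\bar R_{h+\nu}(y)$. By (4.4), (4.1) and (5.3),
$$\tau(x,0)-\sigma(x,0)\ge\sum_{y\in\mathcal A}W(y)\big(\tau(x,y)-\sigma(x,y)\big)-O_\prec(r^{2-d-a}).\tag{5.5}$$

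We have $\nu\sum_yR(0,y)\psi_y=\nu/(h+\nu)$, and the part of this sum outside $\mathcal A$ is $O_\prec(\nu j^2)$. Hence (4.4) gives $\sum_{y\in\mathcal A}W(y)=1+O_\prec(r^{-a})$. By (4.5), $\tau(x,y)=\tau(x,0)+O_\prec(r^{2-d-a+\varepsilon})$ on $\mathcal A$. Finally,
$$\sum_{y\in\mathcal A}W(y)\sigma(x,y)\prec\nu j^{2-d}\sum_y\sigma(x,y)\prec r^{1-d}.$$
Inserting these estimates in (5.5) gives $\sigma(x,0)\prec r^{2-d-a+\varepsilon}$ for every $\varepsilon>0$, which is the claim. $\square$

## 6. Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.2.* Apply Proposition 4.4 at the scales $r$ and $2r$ to the point $x=(2r,0,\dots,0)$. This gives $1/D_r-1/D_{2r}\prec r^{-a}$. Summing over dyadic scales shows that $1/D_r=1/D+O_\prec(r^{-a})$ for some $D\in(0,\beta]$, which proves (1.5). The bound (1.6) follows from Proposition 3.3 and, for $d\ge6$, from Proposition 5.1 and (3.6). $\square$

*Proof of Theorem 1.1.* If $\theta>0$, insert (1.5) and (1.6) into Proposition 3.4.

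For the last assertion, note that at $h=0$ the probability of $0\leftrightarrow x$ equals $M_0^{\{x\}}$. By Lemma 2.1(i), this is at most $m_{\rho,0}$ with $\rho=|x|_\infty-1$. By Lemma 2.3, $m_{\rho,0}\to\theta$ as $\rho\to\infty$. $\square$

## Appendix A. Random forests and the random operator

*Proof of Proposition 1.3.* Fix $x$, and let $U=\Lambda\setminus\{x\}$ and $w=(\beta_{xy})_{y\in U}$. Put
$$s=V_x-(w,H_U^{-1}w),\qquad\check h=h_x+(w,H_U^{-1}h_U).$$
Then $H>0$ if and only if $H_U>0$ and $s>0$. The Schur complement formulas give $\det H=s\det H_U$, $G_{xx}=1/s$ and $\psi_x=\check h/s$. They also show that the integrand of (1.7) is the product of the integrand for $U$ with field $h_U+w$ and the factor
$$s^{1/2}e^{-s/2-\check h^2/(2s)+\check h}.\tag{A.1}$$
Against $ds/\sqrt{2\pi}$, the integral of (A.1) is $1+\check h$, and the integral of (A.1) divided by $s$ is $1$.

The right-hand side of (1.7) is thus affine in $h_x$, with slope equal to the integral for $U$ with field $h_U+w$. At $h=0$ it equals the integral for $U$ with field $w$. The polynomial $Z$ has the same two properties, by deletion and contraction of the edge $x\mathfrak g$, and by regarding $x$ as the ghost. Since $x$ was arbitrary, (1.7) follows by induction on $|\Lambda|$.

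For $x\in S$ we have $\det G_S=s^{-1}\det(H_U^{-1})_{S\setminus\{x\}}$. Integrating over $s$ and iterating gives the first identity in (1.8). The cofactor expansion $G_{xy}=\sum_{\gamma:x\to y}w(\gamma)\det G_\gamma$ and (2.2) give the second, and $M=\tau h$ gives the third.

At fixed $V$, the logarithmic derivative of the integrand in $h_x$ is $1-\psi_x$, and $\partial_x\psi_y=G_{xy}$. With (2.1), this proves (1.9). Differentiation under the integral is justified by comparison with the field $h/2$, for which the density in (1.12) decays superexponentially.

By (A.1), the conditional density of $t_x=\log\psi_x$ given $V_U$ is proportional to $e^{-3t_x/2-\check h\cosh t_x}$. The substitution $t_x\to-t_x$ gives the first statement in (1.10).

For the second, multiply row and column $x$ of $H$, and also $h_x$, by $2^{-1/2}$. This leaves $(h,Gh)$ unchanged and halves $V_x$. If $\beta',h'$ denote the resulting weights, (1.7) gives
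$$\mathbb Ee^{V_x/4}=2^{3/2}\,e^{(1-2^{-1/2})(h_x+\sum_y\beta_{xy})}\,\frac{Z(\beta',h')}{Z(\beta,h)}.$$
The last ratio is at most $1$. $\square$
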